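# Attractive bosons in a rotating harmonic trap have no vortices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider $N$ bosons in an axisymmetric harmonic trap, with a pair potential that increases with distance. For every $N$ and every interaction strength, we prove that the ground state does not depend on the rotation speed as long as the trap confines. The lowest energy at angular momentum $\ell$ is exactly linear in $|\ell|$, and it is attained only by centre-of-mass excitations of the ground state. We also determine all minimizers of the planar attractive Gross–Pitaevskii functional, for all couplings and all speeds, including the critical speed. Finally, we prove axial symmetry of ground states of the focusing Schrödinger equation in a constant magnetic field of any strength, in two and three dimensions.

## 1. Introduction

A rotating Bose gas with repulsive interactions nucleates vortices. An attractive gas in a harmonic trap is expected to stay at rest until the trap stops confining it. If it is forced to carry angular momentum, it should orbit the axis as a whole. We prove this with no small or large parameter.

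### 1.1 Setting

Let $d\in\{2,3\}$ and write $x=(z,y)\in\mathbb C\times\mathbb R^{d-2}$, with $z=x_1+ix_2$. Terms containing $y$ are absent if $d=2$. Put $A(x)=(-x_2,x_1,0)$ and $L=-iA\cdot\nabla$. The one-particle Hamiltonian in the frame rotating at speed $\Omega$ is
$$
-\Delta+|z|^2+\nu^2y^2-\Omega L=\Big(-i\nabla-\tfrac\Omega2A\Big)^2+\Big(1-\tfrac{\Omega^2}4\Big)|z|^2+\nu^2y^2 .
$$
For $|\Omega|\le2$, let $Q_\Omega$ be its quadratic form and $X_\Omega$ its form domain. If $|\Omega|<2$, then $X_\Omega=X_0\subset X_2$. At the critical speed $\Omega=2$ the form is invariant under the magnetic translations
$$
\tau_cu(x)=e^{iA(c)\cdot x}u(z-c,y),\qquad c\in\mathbb C .
$$

For $d=2$ the Gross–Pitaevskii (GP) functional is
$$
\mathcal E_\Omega(u)=Q_\Omega(u)-\frac a2\int|u|^4,\qquad \|u\|_2=1 .
$$
Let $a^*$ be the best constant in $\frac{a^*}2\|u\|_4^4\le\|\nabla u\|_2^2\|u\|_2^2$. For $a>0$ and $\Omega\geq 0$, minimizers exist exactly when $a<a^*$ and $\Omega\le2$ [GS, GLY, GLP].

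### 1.2 Previous results

**GP theory.** Guo, Luo and Yang [GLY] proved that, for fixed $\Omega<2$ and $a$ close enough to $a^*$, the minimizer is unique up to a phase and has no vortices. Guo, Luo and Peng [GLP] treated small $\Omega$, and [X1] treats small mass. At $\Omega=2$, Dinh, Nguyen and Rougerie [DNR] found the blow-up profile as $a\uparrow a^*$. Even at $\Omega=0$, we know of no proof of uniqueness for every $a$. See [GLW] for $a$ near $a^*$, and [HS] for general methods that give uniqueness at almost every mass.

**Constant magnetic fields.** Ground states of the focusing equation exist by Esteban and Lions [EL]. Bonheure, Nys and Van Schaftingen [BNV] proved their symmetry for weak fields and left arbitrary fields open. The magnetic Pekar functional is studied in [X2], for weak fields, and in [X3].

**The $N$-body problem.** The lowest state of given angular momentum is called the *yrast state*. Wilkin, Gunn and Smith [WGS] showed that for attractive contact forces it is a centre-of-mass excitation. Their result holds in the weak coupling limit, that is, after projection onto the lowest Landau level. See also [M], and [HV] for other forces in the same limit. Beyond that limit there is a variational study [T], and there are condensation theorems as $N\to\infty$ and $a\uparrow a^*$ [LNR, DNR].

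The only exact result for general attractive potentials that we know of concerns one particle, and hence two by separation of variables. In a constant magnetic field and a potential increasing in $|z|$, the ground state has $L=0$. This is due to Avron, Herbst and Simon [AHS]; see also [GSt].

### 1.3 New results

Call a potential *admissible* if its negative part is in the Kato class and its positive part is locally in the Kato class. On $\mathbb R^d$ it suffices that $V_-\in L^p+L^\infty$ and $V_+\in L^p_{\rm loc}$ for some $p>d/2$. On $L^2(\mathbb R^{dN})$ let
$$
H_N=\sum_{j=1}^N\big(-\Delta_j+|z_j|^2+\nu^2y_j^2+U(x_j)\big)+\sum_{i<j}w(x_i-x_j),\qquad L=\sum_{j=1}^NL_j ,
$$
with $\nu>0$ and $w$ even. Let $E_N$ be the ground state energy and $\Psi_N>0$ the ground state. Let $E_N(\ell)$ be the lowest energy in the sector $L=\ell$.

**Theorem 1.** *Let $N\ge2$. Let $U$ and $w$ be admissible, and for each $y$ let $U(z,y)$ and $w(z,y)$ be nondecreasing functions of $|z|$.*

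1. *We have $H_N\ge E_N+2|L|$. Hence for every $|\Omega|<2$ the unique ground state of $H_N-\Omega L$ is the positive function $\Psi_N$. For $|\Omega|=2$ it is still a ground state.*
2. *If $U=0$, then for all $\ell\in\mathbb Z$,*
$$E_N(\ell)=E_N+2|\ell| .$$
*If moreover $w$ is not a.e. equal to a function of $y$ alone, then for $\ell\ge0$ the yrast state is unique up to a constant factor and equals*
$$(z_1+\dots+z_N)^\ell\,\Psi_N .$$

All these states are symmetric under permutations, so the theorem also holds on the bosonic subspace. It covers every admissible radial nondecreasing $w$, at any strength. Examples are Gaussian and square wells, and Yukawa and Newtonian attraction.

The inequality in part 1 also holds for $\nu=0$. After scaling, it shows that attractive bosons in a constant magnetic field $B$ have the same ground state energy as in the potential $B^2|z|^2/4$ with no field. This is the $N$-body version of the theorem in [AHS].

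**Theorem 2.** *Let $d=2$ and $0<a<a^*$. Then $\mathcal E_0$ has a unique positive minimizer $u_a$, which is radial and decreasing. Moreover:*

1. *For $0\le\Omega<2$, the minimizers of $\mathcal E_\Omega$ are exactly the functions $e^{i\alpha}u_a$, $\alpha\in\mathbb R$.*
2. *The minimizers of $\mathcal E_2$ are exactly the functions $e^{i\alpha}\tau_cu_a$.*
3. *For real $\ell\ge0$, the minimum of $\mathcal E_0$ under the additional constraint $\langle u,Lu\rangle=\ell$ is $\mathcal E_0(u_a)+2\ell$. It is attained exactly at the functions $e^{i\alpha}\tau_cu_a$ with $|c|^2=\ell$.*

Thus no minimizer has a vortex, in the whole range where minimizers exist.

**Theorem 3.** *Let $d\in\{2,3\}$, $\nu\ge0$, $\mu<2+(d-2)\nu$ and $2<p<\infty$, with $p<6$ if $d=3$. Put*
$$
S_\Omega=\inf\{Q_\Omega(u)-\mu\|u\|_2^2:\ u\in X_\Omega,\ \|u\|_p=1\}.
$$
*Then $S_\Omega=S_0$ for $0\le\Omega\le2$. Every minimizer has the form $e^{i\alpha}\tau_cF$, with $c=0$ if $\Omega<2$. Here $F$ is a minimizer for $S_0$ that is positive, axisymmetric and decreasing in $|z|$.*

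The case $\Omega=2$, $\nu=0$, $\mu<0$ gives, by scaling, axial symmetry at every field strength for the problem of [BNV] in dimensions two and three.

We do not treat traps that are anisotropic in the plane of rotation, potentials with a repulsive core, or uniqueness in Theorem 3.

### 1.4 Method

Theorem 1 rests on two facts.

First, $\Psi_N^2$ is a limit of sums of rotation-invariant densities that are more log-concave in $z$ than $e^{-|z|^2}$. The density $\Psi_N^2$ itself need not be log-concave. The proof adapts the Trotter product argument of Brascamp and Lieb [BL]. Gaussian mixtures were used in a related way for the polaron in [MV].

Second, each of these densities satisfies a sharp Hörmander inequality in each angular momentum sector. That inequality is linear in the density, so it passes to sums. We obtain it by iterating Hörmander's identity [H], in the spirit of [CFM]. The Gaussian case of the operator involved appears in [BC].

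For Theorems 2 and 3 we combine the first fact with Erdős's level-set estimate [E]. The preprint [X3] also cites [E]. We have seen only a version of it without magnetic results, so Section 6 may overlap with its method. Uniqueness follows from a convexity property of the density, together with a continuation argument in the style of Frank and Lenzmann [FL].

## 2. A general theorem

We work on $\mathbb C^n\times\mathbb R^m$, with $n\ge1$ and $m\ge0$. A function has *charge* $\ell\in\mathbb Z$ if $f(e^{i\theta}z,y)=e^{i\ell\theta}f(z,y)$. Let $L$ be the self-adjoint operator equal to $\ell$ on functions of charge $\ell$.

A set $K\subset\mathbb C^n$ is *circled* if $e^{i\theta}K=K$ for all $\theta$. A Borel function $V(z,y)$ is a *well* if $\{z:V(z,y)\le t\}$ is convex and circled for all $y$ and $t$. A sum of wells need not be a well.

**Theorem 4.** *Let $W$ be a finite sum of admissible wells. Let $H=-\Delta+|z|^2+W$ and $E=\inf\operatorname{spec}H$.*

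*(a) We have $H\ge E+2|L|$.*

*(b) Suppose that $H$ has a ground state $\Psi_0$. Let $\Pi$ be the orthogonal projection onto the complex subspace*
$$
T=\{v\in\mathbb C^n:\ \text{for every }t\in\mathbb R,\ W(z+tv,y)=W(z,y)\text{ a.e.}\}.
$$
*For $\ell\ge0$, the eigenfunctions of charge $\ell$ and energy $E+2\ell$ are exactly the functions $P(\Pi z)\Psi_0$, where $P\neq0$ is a holomorphic polynomial on $T$, homogeneous of degree $\ell$.*

We use the following standard facts on admissible potentials [S].

- The negative part is infinitesimally form bounded, and $C_c^\infty$ is a form core.
- A ground state, if it exists, is simple and can be chosen continuous and strictly positive.
- Composition with a surjective linear map preserves admissibility.

We also use Prékopa's theorem [P] that convolutions of log-concave functions are log-concave.

Write $\partial_j=\partial/\partial z_j$ and $|\partial f|^2=\sum_j|\partial_jf|^2$, and likewise for $\bar\partial$. Then
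$$
|\nabla_zf|^2=2|\partial f|^2+2|\bar\partial f|^2. \tag{1}
$$

## 3. A Hörmander inequality with charge

**Lemma 5.** *Let $\phi=|z|^2+\psi$, where $\psi$ is smooth, convex and of charge $0$. If $f\in C_c^\infty(\mathbb C^n)$ has charge $\ell\ge0$, then*
$$
\int|\partial f|^2e^{-\phi}\ge\ell\int|f|^2e^{-\phi}.
$$

*Proof.* Norms and adjoints refer to $L^2(e^{-\phi})$. We have $\partial_j^*=-\bar\partial_j+\bar\partial_j\phi$ and $[\partial_k,\partial_j^*]=\partial_k\bar\partial_j\phi$. The operator $\square=\sum_j\partial_j^*\partial_j$ is elliptic and is nonnegative on $C_c^\infty$.

Suppose that $v\in L^2(e^{-\phi})$ solves $\square v=-cv$ in distributions, with $c\ge0$. Then $v$ is smooth. For real $\chi\in C_c^\infty$, testing with $\chi^2v$ gives
$$
\|\partial(\chi v)\|^2+c\|\chi v\|^2=\|v\,\partial\chi\|^2 .
$$
Take $\chi=1$ on larger and larger balls, with $\|\nabla\chi\|_\infty\to0$.

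For $c=1$ we get $v=0$, so $\square$ is essentially self-adjoint. For $c=0$ we get $\partial v=0$. Thus the kernel of the closure consists of antiholomorphic functions, and it contains no nonzero function of positive charge. The closure commutes with rotations. Its part $\square_\ell$ in the sector of charge $\ell$ has the test functions of charge $\ell$ as a core.

We prove $\square_\ell\ge\ell$ by induction. The case $\ell=0$ is trivial. Let $g\in C_c^\infty$ have charge $\ell\ge1$. The commutation relation gives
$$
\|\square g\|^2=\sum_j\|\partial(\partial_jg)\|^2+\int\sum_{j,k}(\partial_k\bar\partial_j\phi)\,\partial_jg\,\overline{\partial_kg}\;e^{-\phi}.
$$
Each $\partial_jg$ has charge $\ell-1$, so the first term is at least $(\ell-1)\|\partial g\|^2$. Convex functions are plurisubharmonic, so the second term is at least $\|\partial g\|^2$. Therefore
$$
\|\square g\|^2\ge\ell\,\langle g,\square g\rangle .
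$$
This extends to the domain of $\square_\ell$, whose spectrum therefore lies in $\{0\}\cup[\ell,\infty)$. Since $0$ is not an eigenvalue, $\square_\ell\ge\ell$. ∎

## 4. The structure of the ground state

Put $G(z)=e^{-|z|^2/2}$. Let $\mathcal F$ be the set of bounded functions $q\ge0$ on $\mathbb C^n$ such that all the sets $\{q\ge t\}$ are convex and circled. Let $\mathcal C$ be the closure in $L^2(\mathbb C^n)$ of the finite sums $\sum_iGq_i$ with $q_i\in\mathcal F$. It is a closed convex cone.

By the layer cake formula, each $q\in\mathcal F$ is a uniform limit of positive combinations of indicators of circled convex sets. So $\mathcal C$ is also generated by the functions $G1_K$, with $K$ circled, convex and of positive measure.

**Lemma 6.**

*(i) The cone $\mathcal C$ is invariant under multiplication by elements of $\mathcal F$, and under $e^{-t(-\Delta_z+|z|^2)}$ for $t>0$.*

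*(ii) If $\Phi\in\mathcal C$ and $f\in C_c^\infty(\mathbb C^n)$ has charge $\ell\ge0$, then*
$$
\int|\partial f|^2\Phi^2\ge\ell\int|f|^2\Phi^2 . \tag{2}
$$

*(iii) If $Gh\in\mathcal C$ and $h$ is continuous, then for $z,\zeta\in\mathbb C^n$ and $0\le s\le1$,*
$$
h\big((1-s)z+s\zeta\big)\ge h(z)+h(\zeta)-h(0). \tag{3}
$$

*Proof.* (i) It suffices to check the generators $G1_K$. If $q\in\mathcal F$, then $q1_K\in\mathcal F$, which gives the first claim. By Mehler's formula,
$$
e^{-t(-\Delta_z+|z|^2)}(G1_K)=e^{-2nt}\,G\,q_t,\qquad q_t(z)=\pi^{-n}\int1_K\big(e^{-2t}z+\sqrt{1-e^{-4t}}\,\zeta\big)e^{-|\zeta|^2}d\zeta .
$$
The function $q_t$ is smooth, positive, bounded and of charge $0$. It is log-concave by Prékopa's theorem. In particular $q_t\in\mathcal F$.

(ii) Letting $t\downarrow0$ in this formula shows that the finite sums $\Phi=\sum_iGe^{-\psi_i}$, with $\psi_i$ as in Lemma 5, are dense in $\mathcal C$. For such a sum,
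$$
\Phi^2=\sum_{i,j}e^{-|z|^2-\psi_i-\psi_j}.
$$
Apply Lemma 5 to each term and add. Both sides of (2) are continuous in $\Phi\in L^2$.

(iii) Every $q\in\mathcal F$ attains its maximum at $0$. Hence
$$
q((1-s)z+s\zeta)\ge\min\{q(z),q(\zeta)\}\ge q(z)+q(\zeta)-q(0).
$$
Inequality (3) is preserved by sums and by pointwise limits.

Choose positive combinations $h_k$ of indicators $1_K$ with $h_k\to h$ in $L^2_{\rm loc}$. Let $\rho_\varepsilon$ be the normalized indicator of the ball $\{|z|<\varepsilon\}$. By Prékopa's theorem $1_K*\rho_\varepsilon\in\mathcal F$, so $h_k*\rho_\varepsilon$ satisfies (3). Let $k\to\infty$ and then $\varepsilon\to0$. ∎

**Proposition 7.** *In the setting of Theorem 4(b), the positive ground state satisfies $\Psi_0(\cdot,y)\in\mathcal C$ for a.e. $y$.*

*Proof.* Let $\widetilde{\mathcal C}$ be the set of $\Phi\in L^2(\mathbb C^n\times\mathbb R^m)$ with $\Phi(\cdot,y)\in\mathcal C$ for a.e. $y$. It is a closed convex cone.

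This cone is invariant under $e^{t\Delta_y}$, which averages slices with positive weights. By Lemma 6(i) it is invariant under $e^{-t(-\Delta_z+|z|^2)}$. It is also invariant under multiplication by $e^{-tV}$ for any bounded well $V$, because $e^{-tV(\cdot,y)}\in\mathcal F$.

Write $W=\sum_iV_i$, with each $V_i$ an admissible well. If the $V_i$ are bounded, then $e^{-tW}=\prod_ie^{-tV_i}$ preserves $\widetilde{\mathcal C}$. By the Trotter product formula, so does $e^{-tH}$.

In general, replace $V_i$ by the bounded well $\max\{-b,\min\{V_i,b'\}\}$. Let $b'\uparrow\infty$ and then $b\uparrow\infty$. By the monotone convergence theorems for forms [RS, Theorems S.14 and S.16], the semigroups converge strongly. So $e^{-tH}$ again preserves $\widetilde{\mathcal C}$.

Finally take $\Phi=G(z)e^{-|y|^2}\in\widetilde{\mathcal C}$. As $t\to\infty$, the functions $e^{-t(H-E)}\Phi$ converge in $L^2$ to a positive multiple of $\Psi_0$. ∎

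## 5. Proofs of Theorems 4 and 1

### Proof of Theorem 4(a)

The operator $H$ commutes with rotations and with complex conjugation. So it suffices to bound $\langle\Psi,H\Psi\rangle$ for $\Psi\in C_c^\infty$ of charge $\ell\ge0$.

Suppose first that $\Psi_0$ exists. It has charge $0$. Thus $f=\Psi/\Psi_0$ has charge $\ell$ and compact support, and it lies in $H^1\cap L^\infty$. Testing the equation for $\Psi_0$ with $|f|^2\Psi_0$ gives
$$
\langle\Psi,(H-E)\Psi\rangle=\int|\nabla f|^2\Psi_0^2 .
$$

By Proposition 7 and (2), integrated in $y$, every test function $g$ of charge $\ell$ satisfies
$$
\int|\partial g|^2\Psi_0^2\ge\ell\int|g|^2\Psi_0^2 .
$$
This extends to $g=f$, since radial mollification preserves charge and $\Psi_0$ is locally bounded. With (1) we obtain
$$
\langle\Psi,(H-E-2\ell)\Psi\rangle\ge\int\big(2|\bar\partial f|^2+|\nabla_yf|^2\big)\Psi_0^2\ge0. \tag{4}
$$

In general, add the well $\varepsilon|y|^2$ to $W$. The new operator has compact resolvent, and its ground state energy is at least $E$. Hence
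$$
\langle\Psi,H\Psi\rangle+\varepsilon\|y\Psi\|^2\ge(E+2\ell)\|\Psi\|^2 .
$$
Let $\varepsilon\to0$. ∎

### Proof of Theorem 4(b)

The operator $H$ separates into a harmonic oscillator on $T$ and an operator in the remaining variables. So the listed functions are eigenfunctions with energy $E+2\ell$.

Conversely, let $\Psi$ be an eigenfunction of charge $\ell\ge0$ and energy $E+2\ell$.

*Step 1: $\Psi/\Psi_0$ is a polynomial.* Approximate $\Psi$ in form norm by test functions of charge $\ell$, and apply (4). It follows that $P=\Psi/\Psi_0$ satisfies $\bar\partial P=0$ and $\nabla_yP=0$ in distributions. So $P$ is an entire function of $z$ of charge $\ell$, that is, a homogeneous polynomial of degree $\ell$.

*Step 2: a first-order equation.* Write $\Psi_0=Gh$. The function $h$ is positive, continuous, of charge $0$, and in $H^1_{\rm loc}$. By Proposition 7 and continuity, $h(\cdot,y)$ satisfies (3) for every $y$.

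Since $P$ is harmonic and homogeneous of degree $\ell$,
$$
(H-E)(P\Psi_0)=-2\nabla P\cdot\nabla\Psi_0=2\ell P\Psi_0-2G\,\nabla P\cdot\nabla h .
$$
Therefore
$$
\nabla P\cdot\nabla h=0\quad\text{a.e.} \tag{5}
$$

*Step 3: the directions in which $h$ is constant.* Let $T_0$ be the set of $v\in\mathbb C^n$ such that $h(z+tv,y)=h(z,y)$ for all $z$, $y$ and $t\in\mathbb R$. It is a complex subspace, because $h$ has charge $0$.

Use unitary coordinates $z=(\xi,\zeta)\in T_0\oplus T_0^\perp$. The equation for $\Psi_0$ reads
$$
(W+2n-E)h=\Delta h-2\,\zeta\cdot\nabla_\zeta h ,
$$
where the dot is the real scalar product. So $W$ does not depend on $\xi$, and $T_0\subset T$. It remains to show that $P$ depends only on $\xi$.

*Step 4: $P$ does not depend on $\zeta$.* Write $P=\sum_\beta\xi^\beta P_\beta(\zeta)$, with each $P_\beta$ homogeneous. Since $h$ is real and independent of $\xi$, equation (5) gives
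$$
\nabla(\operatorname{Re}P_\beta)\cdot\nabla h=0\quad\text{a.e., for each }\beta .
$$
So $h$ is constant along the orbits of the smooth vector field $\nabla\operatorname{Re}P_\beta$. To see this, use flow-box coordinates and the continuity of $h$.

Suppose that some $P_\beta\ne0$ has degree $k\ge1$. Then $\operatorname{Re}P_\beta$ attains a positive maximum $M$ on the unit sphere of $T_0^\perp$, at a point $v$. By Lagrange's rule and homogeneity,
$$
\nabla\operatorname{Re}P_\beta(tv)=kMt^{k-1}v\qquad(t>0).
$$
So the open ray through $v$ lies in one orbit. Since $h$ is continuous and even in $z$, we get $h(tv,y)=h(0,y)$ for all $t\in\mathbb R$ and all $y$.

Now apply (3) to the points $z$ and $tv/s$, and let $s\downarrow0$. This gives $h(z+tv,y)\ge h(z,y)$ for all $z$, $y$ and $t$. Replacing $(z,t)$ by $(z+tv,-t)$ gives the reverse inequality. Hence $v\in T_0$, a contradiction. ∎

### Proof of Theorem 1

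Take $n=N$ and $m=N(d-2)$. The functions $\nu^2y_j^2$, $U(x_j)$ and $w(x_i-x_j)$ are admissible wells. Indeed, their sublevel sets in $(z_1,\dots,z_N)$ are preimages of circled convex subsets of $\mathbb C$ under complex linear maps.

Theorem 4(a) gives $H_N\ge E_N+2|L|$. Therefore
$$
H_N-\Omega L\ge E_N+(2-|\Omega|)|L| .
$$
On the sector $L=0$ the left side equals $H_N$. This proves part 1.

Let $U=0$. Then $(1,\dots,1)\in T$, so by Theorem 4(b) the function $(z_1+\dots+z_N)^\ell\Psi_N$ has energy $E_N+2\ell$. With part 1 and complex conjugation, this gives the formula for $E_N(\ell)$.

For uniqueness we show that $T=\mathbb C(1,\dots,1)$. Suppose that $v\in T$ has two different components. For a.e. configuration, $W(z+kv,y)=W(z,y)$ for all $k\in\mathbb N$. Put $w_\infty(y)=\sup_zw(z,y)$ and let $k\to\infty$. We find
$$
\sum_{i<j,\ v_i\ne v_j}\big(w_\infty(y_i-y_j)-w(x_i-x_j)\big)=0\quad\text{a.e.}
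$$
Every term is nonnegative. Hence $w(z,y)=w_\infty(y)$ a.e., contrary to the hypothesis. Theorem 4(b) now gives uniqueness. ∎

## 6. Symmetry of nonlinear ground states

We return to $\mathbb R^d=\mathbb C\times\mathbb R^{d-2}$ and write $r=|z|$ and $s_\pm=\max\{\pm s,0\}$.

Call $u\in X_2$ *regular* if it is $C^1$, is smooth on $\{u\ne0\}$, and tends to $0$ at infinity. Test functions are regular. Minimizers at $\Omega=2$ in Theorems 2 and 3 are regular too. Their smoothness follows from elliptic regularity. Their decay follows from the local bound for subsolutions, because Kato's inequality gives $-\Delta|u|\le C(1+|u|^{p-2})|u|$ with $p$ subcritical ($p=4$ in Theorem 2).

For regular $u$, let $F(\cdot,y)$ be the symmetric decreasing rearrangement of $|u(\cdot,y)|$. Then $F$ is continuous and tends to $0$ at infinity. By the diamagnetic and Pólya–Szegő inequalities [LL], $\nabla_zF\in L^2$. Rearrangement is a contraction in $L^2$, so difference quotients give
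$$
\|\partial_yF\|_2\le\|\partial_y|u|\|_2\le\|\partial_yu\|_2 . \tag{6}
$$
Define
$$
J(F)=\int\Big((\partial_rF+rF)_-^2+2F^2+|\partial_yF|^2+\nu^2y^2F^2\Big).
$$

**Lemma 8.** *If $u$ is regular, then $Q_2(u)\ge J(F)$. If equality holds, $F>0$ and $\partial_rF+rF\le0$, then $u=e^{i\alpha}\tau_cF$ for some $\alpha$ and $c$.*

*Proof.* First let $d=2$. The first estimate follows Erdős [E]. Put $f=|u|$. On $\{u\ne0\}$,
$$
|(\nabla-iA)u|^2=|\nabla f|^2+f^2|v|^2,\qquad v=\operatorname{Im}\frac{\nabla u}u-A,\qquad\operatorname{curl}v=-2 .
$$
By Sard's theorem, a.e. $t\in(0,\max f)$ is a regular value of $f$. For such $t$, let
$$
\sigma(t)=|\{f>t\}|,\qquad g(t)=\int_{f=t}|\nabla f| .
$$
The set $\{f\ge t\}$ contains no zero of $u$. Stokes' theorem and the Cauchy–Schwarz inequality give
$$
4\sigma(t)^2\le\Big(\int_{f=t}|v|\Big)^2\le g(t)\int_{f=t}\frac{|v|^2}{|\nabla f|}.
$$
By the coarea formula and the identity $\int2t\sigma\,dt=\|f\|_2^2$,
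$$
Q_2(u)\ge\int\Big(g+\frac{4t^2\sigma^2}g\Big)dt=2\|F\|_2^2+\int\frac{(g-2t\sigma)^2}g\,dt .
$$

Let $g_*(t)=2\pi r|F'(r)|$, where $\pi r^2=\sigma(t)$. Apply the Pólya–Szegő inequality to $\min\{f,t_2\}-\min\{f,t_1\}$ for $0<t_1<t_2$. It gives $\int_{t_1}^{t_2}g\ge\int_{t_1}^{t_2}g_*$. So $g\ge g_*$ a.e.

The function $g\mapsto(g-2t\sigma)_+^2/g$ is nondecreasing. Hence
$$
\int\frac{(g-2t\sigma)^2}g\,dt\ge\int\frac{(g_*-2t\sigma)_+^2}{g_*}\,dt=\int_{\mathbb R^2}(F'+rF)_-^2 ,
$$
where we substituted $t=F(r)$. This proves the inequality.

Now assume the hypotheses of the equality case. Then $g_*\ge2t\sigma$, and in this range the function above is strictly increasing. So $g=g_*$ a.e. Also $F'<0$ a.e.

We use the theorem of Brothers and Ziemer [BZ]. If a nonnegative, compactly supported $H^1$ function has the same Dirichlet integral as its rearrangement, and the gradient of the rearrangement is nonzero a.e. on its support, then the two functions are translates. Applied to $(f-t)_+$ for all small $t>0$, it gives $f=F(\cdot-c)$, where $c$ is the unique maximum point of $f$.

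After a magnetic translation we may take $c=0$. Then $u=Fe^{i\vartheta}$, with $\vartheta$ smooth and real on $\mathbb R^2$. Since $A\cdot\nabla\vartheta$ has mean zero on each circle about the origin,
$$
Q_2(u)=\int\big(|\nabla F|^2+r^2F^2+F^2|\nabla\vartheta|^2\big)=J(F)+\int F^2|\nabla\vartheta|^2 .
$$
So $\vartheta$ is constant.

For $d=3$, apply the planar inequality on each slice and use (6). In the equality case,
$$
u(\cdot,y)=e^{i\alpha(y)}\tau_{c(y)}F(\cdot,y)
$$
for a.e. $y$. The centres $c(y)$ are locally bounded, because $F(0,y)>0$ and $u\to0$ at infinity. By continuity, such a representation therefore holds for every $y$, and $u$ has no zeros.

Equality in the second inequality of (6) now shows that $u/|u|=e^{i\alpha(y)+iA(c(y))\cdot x}$ does not depend on $y$. So $c$ and $e^{i\alpha}$ are constant. ∎

For a bounded well $V$ on $\mathbb R^d$, put
$$
H_V=-\Delta+r^2+\nu^2y^2+V,\qquad E(V)=\inf\operatorname{spec}H_V .
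$$

**Proposition 9.** *If $u$ is regular, then*
$$
Q_2(u)+\int VF^2\ge E(V)\|u\|_2^2 .
$$
*If equality holds and $F$ is a ground state of $H_V$, then $u=e^{i\alpha}\tau_cF$.*

*Proof.* By Lemma 8, the inequality follows from
$$
J(F)+\int VF^2\ge E(V)\|F\|_2^2 . \tag{7}
$$
By dominated convergence we may replace $F$ by $(F-\delta)_+$, so we assume that $F$ has compact support. Adding $\varepsilon y^2$ to the potential as in Section 5, we may also assume that $H_V$ has a ground state $Gk>0$.

By Proposition 7 and (3) with $\zeta=0$, the function $k$ is nonincreasing in $r$. Write $F=Gh$, so that $\partial_rF+rF=G\,\partial_rh$. Put $b=h\nabla k/k$. Its radial component $b_r$ is nonpositive, and therefore
$$
(\partial_rh)_-^2\ge2b_r\,\partial_rh-b_r^2 .
$$
Adding the inequality $|\partial_yh|^2\ge2b_y\partial_yh-b_y^2$ gives
$$
(\partial_rh)_-^2+|\partial_yh|^2\ge2b\cdot\nabla h-|b|^2=\nabla k\cdot\nabla(h^2/k).
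$$
Multiply by $G^2$ and integrate. The equation
$$
-\operatorname{div}(G^2\nabla k)=\big(E(V)-2-\nu^2y^2-V\big)G^2k
$$
then yields (7).

If $F$ is a ground state, then $F>0$ and $F/G$ is nonincreasing in $r$. So $\partial_rF+rF\le0$, and the equality case of Lemma 8 applies. ∎

### Proof of Theorem 3, and of Theorem 2 apart from uniqueness

At $\Omega=0$ both infima can be taken over real functions, and these have $\langle u,Lu\rangle=0$. So rotation does not raise either infimum.

*The GP functional at $\Omega=2$.* Let $u$ be regular with $\|u\|_2=1$. Take $V=-aF^2$, and let $\varphi>0$ be the normalized ground state of $H_V$. By Proposition 9,
$$
\mathcal E_2(u)\ge E(V)+\frac a2\int F^4=\mathcal E_0(\varphi)+\frac a2\int(\varphi^2-F^2)^2\ge\inf\mathcal E_0 .
$$
By density, $\inf\mathcal E_2=\inf\mathcal E_0$.

For a minimizer $u$, equality holds throughout. So $F=\varphi$ is a positive radial minimizer of $\mathcal E_0$, and $u=e^{i\alpha}\tau_cF$.

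*Theorem 3 at $\Omega=2$.* Let $u$ be regular with $\|u\|_p=1$. Take $V=-S_0F^{p-2}$, noting that $S_0>0$. For $\varphi\in X_0$, Hölder's inequality gives
$$
Q_0(\varphi)-\mu\|\varphi\|_2^2\ge S_0\|\varphi\|_p^2\ge S_0\int F^{p-2}|\varphi|^2 . \tag{8}
$$
So $E(V)\ge\mu$. Proposition 9 then gives $Q_2(u)-\mu\|u\|_2^2\ge S_0$. By density, $S_2=S_0$.

For a minimizer $u$, we have $E(V)=\mu$ and equality in Proposition 9. Since $V\to0$ at infinity, $\mu$ lies below the essential spectrum of $H_V$. So $H_V$ has a ground state $\varphi$, and $\varphi$ gives equality in (8). Equality in Hölder's inequality makes $\varphi$ proportional to $F$. Hence $F$ is a positive minimizer for $S_0$, and $u=e^{i\alpha}\tau_cF$.

*Both problems at $\Omega<2$.* Fix a normalized $u\in X_0$. The excess of the functional over its infimum at $\Omega=0$ is an affine function of $\Omega$, with slope $-\langle u,Lu\rangle$. It is nonnegative at $\Omega=2$, and at $\Omega=-2$ by complex conjugation. So it is nonnegative on $[-2,2]$.

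If it vanishes at an interior point, it vanishes identically. Then $u$ is a minimizer at $\Omega=2$ and $\langle u,Lu\rangle=0$. So $u=e^{i\alpha}\tau_cF$, and $c=0$ because
$$
\langle\tau_cF,L\tau_cF\rangle=|c|^2\|F\|_2^2 . \tag{9}
$$
This proves Theorem 3.

Parts 1 and 2 of Theorem 2 follow once $\mathcal E_0$ is known to have only one positive radial minimizer. Part 3 then follows from part 2, from (9), and from $\mathcal E_0(u)=\mathcal E_2(u)+2\langle u,Lu\rangle$. ∎

## 7. Uniqueness for every $a<a^*$

In this section $d=2$. For $0\le a<a^*$, call $(u,\mu)$ a *stable state* if $u\in X_0$ is positive and radial,
$$
(-\Delta+r^2-au^2)u=\mu u,\qquad\|u\|_2=1, \tag{10}
$$
and the form of
$$
\mathcal L=-\Delta+r^2-\mu-3au^2
$$
is nonnegative on $u^\perp$. By the second variation, every positive radial minimizer of $\mathcal E_0$ gives a stable state. By elliptic bootstrapping, $u$ is a Schwartz function, and so is any solution $\eta\in X_0$ of $\mathcal L\eta=cu$.

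**Lemma 10.** *For a stable state, $\mathcal L$ is strictly positive on $u^\perp$.*

*Proof.* If $a=0$, then $u$ is the Gaussian and the claim is clear. Let $a>0$. The operator $\mathcal L$ has compact resolvent. Let $\mathcal L_k$ be its radial part in angular momentum $k$. Stability gives $\mathcal L_1\ge0$.

*Step 1: the nonradial sectors.* Differentiating (10) gives
$$
\mathcal L_1u'=-2ru. \tag{11}
$$
If $0$ were an eigenvalue of $\mathcal L_1$, it would have a nonnegative eigenfunction. By (11) that eigenfunction would be orthogonal to $ru$, which is impossible. Hence $\mathcal L_k\ge\mathcal L_1>0$ for all $k\ge1$.

Testing with $g_-$ now shows that, for $k\geq 1$, $\mathcal L_kg\ge0$ implies $g\ge0$. In particular $u'\le0$. In fact $u'<0$ for $r>0$, since at an interior zero $u'$ would have a maximum, contradicting (11).

*Step 2: the density is strictly convex in $s=r^2$.* Write $u=v(s)$. Then $\bar\partial u=zv'$ and $\bar\partial^2u=z^2v''$. Applying $\bar\partial^2$ to (10) gives
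$$
\mathcal L_2(r^2v'')=r^2\big(-2v'+6av\,v'^2\big)\ge0 .
$$
So $v''\ge0$ by Step 1. Therefore $(v^2)''=2v'^2+2vv''>0$ for $s>0$.

*Step 3: the radial sector.* Suppose that $\eta\ne0$ is real and radial, with $\eta\perp u$ and $\langle\eta,\mathcal L\eta\rangle=0$. Then $\mathcal L\eta=cu$ for some constant $c$. Changing the sign of $\eta$ if necessary, assume $c\ge0$.

From (10) and its behaviour under scaling,
$$
\mathcal Lu=-2au^3,\qquad\mathcal L(u+ru')=2\mu u-4r^2u .
$$
Also $u+ru'\perp u$. Pairing these identities with $\eta$, we get
$$
\int u\eta=0,\qquad\int r^2u\eta=0,\qquad\int u^3\eta=-\frac c{2a}\le0 . \tag{12}
$$

The set $\{\eta<0\}$ is nonempty, and we claim that it is connected.

If $c>0$, the restriction $\eta_1$ of $\eta$ to any component satisfies $\langle\eta_1,\mathcal L\eta_1\rangle=c\int u\eta_1<0$. Two components would give a two-dimensional space on which $\mathcal L$ is negative. This contradicts stability.

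If $c=0$, note that $\mathcal L$ has exactly one negative eigenvalue, so $0$ is its second eigenvalue. The claim then follows from Courant's nodal theorem.

So $\{\eta<0\}$ is an interval in the variable $s$, with endpoints $0\le s_1<s_2\le\infty$. If $s_2=\infty$, then $\int(s_1-r^2)u\eta>0$, which contradicts (12).

If $s_2<\infty$, let $\lambda(s)$ be the affine function that agrees with $v^2$ at $s_1$ and $s_2$. By Step 2, $v^2-\lambda$ is negative on $(s_1,s_2)$ and nonnegative elsewhere. Using the first two relations in (12),
$$
\int u^3\eta=\int\big(u^2-\lambda(r^2)\big)u\eta>0 .
$$
This contradicts the third relation. ∎

**End of the proof of Theorem 2.** Fix $a_0<a^*$. We show that there is at most one stable state at $a_0$.

*Local continuation.* Regard (10) as an equation for $(u,\mu)$, with $u$ in the real radial subspace of $X_0$. Its linearization is
$$
(\eta,c)\mapsto\big(\mathcal L\eta-cu,\ 2\langle u,\eta\rangle\big).
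$$
This map is Fredholm of index zero. At a stable state it is injective, by Lemma 10. By the implicit function theorem, each stable state lies on a locally unique $C^1$ branch $a\mapsto(u_a,\mu_a)$.

Nearby points of the branch with $a\ge0$ are again stable states. Indeed, coercivity of $\mathcal L$ on $u^\perp$ is an open condition. Also $\mu_a$ remains the simple lowest eigenvalue of $-\Delta+r^2-au_a^2$, so $u_a$ remains positive.

*Global continuation.* Follow the branch from $a_0$ towards smaller $a$. Let $e(a)$ be the GP energy of $u_a$ at coupling $a$. By (10) and the definition of $a^*$,
$$
e'(a)=-\frac12\int u_a^4,\qquad e(a)\ge\Big(1-\frac a{a^*}\Big)Q_0(u_a)\ge\frac{a^*-a}2\int u_a^4 .
$$
Thus $|e'|\le e/(a^*-a_0)$. By Gronwall's inequality, $u_a$ is bounded in $X_0$ and $\mu_a$ is bounded.

The embedding $X_0\subset L^2\cap L^4$ is compact, and
$$
u_a=(-\Delta+r^2)^{-1}(\mu_au_a+au_a^3).
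$$
So at the lower endpoint of the branch a subsequence converges in $X_0\times\mathbb R$. Its limit is a stable state. Local continuation and local uniqueness at that state extend the branch. Hence the branch exists on all of $[0,a_0]$.

At $a=0$ the only stable state is the Gaussian. So any two such branches agree at $0$. The set where they agree is closed, and it is open by local uniqueness. They therefore agree at $a_0$. ∎
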